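# Near-Optimal Variance-Reduced Krasnosel'skiĭ–Mann Methods for Finite-Sum Fixed-Point Problems in the Sup Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $x=Fx$, where $F$ is the average of $n$ operators that are nonexpansive in the sup norm. When the summands are convex and order-preserving, as Bellman operators are, we give a variance-reduced Krasnosel'skiĭ–Mann method that reaches residual $\epsilon$ with $\widetilde O(n+R/\epsilon)$ component evaluations. Here $R$ bounds the initial distance to a solution. If $F$ is a $(1-\alpha)$-contraction, the method converges linearly and spends $\widetilde O(n+1/\alpha)$ evaluations per halving of the error.

As a consequence, a $\gamma$-discounted Markov decision process with $p$ state–action pairs and transition matrix $P$ can be solved to high accuracy in time $\widetilde O(\mathrm{nnz}(P)+p/(1-\gamma))$. This improves the bound $\widetilde O(\mathrm{nnz}(P)+p/(1-\gamma)^2)$ of truncated variance-reduced value iteration.

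Our oracle bound is optimal up to logarithmic factors among all randomized algorithms. Convexity is essential: without it, we show that the complexity is $\widetilde\Theta(n+\sqrt n\,R/\epsilon)$.

## 1. Introduction

This paper determines, up to logarithmic factors, how much variance reduction can accelerate Krasnosel'skiĭ–Mann (KM) iterations for finite sums in the sup norm. It then applies the result to dynamic programming.

### 1.1. Problem statement

We consider the finite-sum fixed-point problem

$$\text{find } x^\star\in\mathbb R^p \text{ such that } x^\star=Fx^\star,\qquad Fx:=\frac1n\sum_{i=1}^nF_ix. \tag{FP}$$

An oracle call returns $F_ix$ for a chosen pair $(i,x)$. Throughout, $\|\cdot\|$ is the sup norm, and inequalities between vectors are coordinatewise.

**Assumption 1.** Every summand $F_i:\mathbb R^p\to\mathbb R^p$ has the following properties.

- (a) It is nonexpansive: $\|F_ix-F_iy\|\le\|x-y\|$.
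- (b) It is order-preserving: $x\le y$ implies $F_ix\le F_iy$.
- (c) Each of its coordinates is a convex function.

Sampled Bellman operators satisfy Assumption 1, with or without entropy regularization. Concave operators are covered by passing to $x\mapsto-F(-x)$. Shapley operators of two-player games satisfy (a) and (b), but in general not (c).

For the Euclidean version of (FP), Tran-Dinh [1] obtains the complexity $O(n+n^{2/3}/\epsilon)$, and Cai, Alacaoglu and Diakonikolas [2] obtain $\widetilde O(n+\sqrt n/\epsilon)$. Regularizing the linearly convergent methods of [3, 4] makes the two costs additive, giving $\widetilde O(n+1/\epsilon)$.

These results rely on the cocoercivity of $\mathbb I-F$, which lets the progress of an iteration pay for its variance. Cocoercivity is not available in the sup norm, where Bellman equations live. We ask whether an additive bound holds there nevertheless.

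### 1.2. Proposed method

Suppose first that $F$ is a $(1-\alpha)$-contraction, with $\alpha\in(0,1]$. The method runs in epochs. An epoch receives a point $x^0$ and a number $\Delta>0$ such that

$$Fx^0\le x^0,\qquad x^0-x^\star\le\Delta\mathbf 1. \tag{1}$$

It uses the parameters

$$J:=\lceil\log_2(4/\alpha)\rceil,\qquad K:=2^J,\qquad h:=\Delta/K,\qquad\kappa:=1/(100J). \tag{2}$$

**Our method.** *For $k=0,\dots,K-1$, construct the estimator $\widetilde F^k$ of $Fx^k$ described in Section 2, and update*

$$x^{k+1}:=\max\big\{x^k-h\mathbf 1,\ \min\{x^k,\widetilde F^k\}\big\}. \tag{VCKM}$$

*Start the next epoch from $x^K$, with $\Delta/2$ in place of $\Delta$.*

Each coordinate of $x^{k+1}$ is a convex combination of the corresponding coordinates of $x^k$ and $\widetilde F^k$. Thus (VCKM) is a variance-reduced, clipped KM iteration with coordinatewise averaging parameters. We handle a nonexpansive $F$ by anchoring it at the starting point.

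### 1.3. Applications to Markov decision processes

Consider a Markov decision process (MDP) with $p$ state–action pairs, rewards $r(s,a)\in[0,1]$, transition matrix $P$ and discount factor $\gamma\in(0,1)$. Its optimal $Q$-function is the fixed point of

$$(Fx)(s,a):=r(s,a)+\gamma\sum_{s'}P(s'\mid s,a)\max_{a'}x(s',a'). \tag{3}$$

An exact evaluation of $F$ costs $O(\mathrm{nnz}(P))$ operations. Replacing each sum by one sampled next state gives an operator that satisfies Assumption 1 and costs only $O(p)$ operations. Oracle bounds for (FP) therefore translate into running times.

### 1.4. Our contribution

- (a) We introduce a multiscale estimator of $Fx^k$ that uses polylogarithmically many samples per iteration on average (Section 2).
- (b) We prove that an epoch halves the error (Theorem 1). This gives the complexity $\widetilde O(n+1/\alpha)$ for contractions and $\widetilde O(n+R/\epsilon)$ for nonexpansive operators (Theorem 2).
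- (c) We prove lower bounds against arbitrary randomized algorithms (Theorem 3). They show that $n+R/\epsilon$ is optimal up to logarithmic factors. Together with Proposition 1, they also show that dropping Assumption 1(c) raises the complexity to $\widetilde\Theta(n+\sqrt n R/\epsilon)$.
- (d) We solve discounted MDPs in time $\widetilde O(\mathrm{nnz}(P)+p/(1-\gamma))$, with consequences for average-reward MDPs and for the generative model (Section 5).

**Comparison with prior works.** The table lists running times for discounted MDPs, up to logarithmic factors.

| Method | Running time |
|---|---|
| Value iteration | $\mathrm{nnz}(P)/(1-\gamma)$ |
| Variance-reduced value iteration [5] | $\mathrm{nnz}(P)+p/(1-\gamma)^3$ |
| Truncated variance-reduced value iteration [6] | $\mathrm{nnz}(P)+p/(1-\gamma)^2$ |
| Trading exact evaluations against samples (see [7]) | $\mathrm{nnz}(P)+\sqrt{p\,\mathrm{nnz}(P)}/(1-\gamma)$ |
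| **This paper** | $\mathrm{nnz}(P)+p/(1-\gamma)$ |

Our time is nearly linear in the input size whenever the horizon $1/(1-\gamma)$ is at most the average number of nonzeros in a row of $P$. The earlier bounds in the table require the horizon to be at most the square root of that number. To our knowledge, the last line is new.

Interior-point methods [8] are incomparable. They depend only logarithmically on the horizon, but they take time $\widetilde O(pS+S^{2.5})$ for $S$ states.

### 1.5. Related work

*Variance reduction in dynamic programming.* The closest work is that of Jin, Karmarkar, Sidford and Wang [6], from which we take the idea of capping the movement of each coordinate. Monotone iterates and one-sided estimates come from [5, 9]. The law of total variance is used for MDPs in [9, 10], and variance-dependent confidence bonuses appear in [9, 11].

These works apply the law of total variance over the whole horizon. Our new ingredient is a version that holds on every time window, for differences of iterates, together with an estimator that exploits all window lengths at once.

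*Nested estimators.* Snapshots at several time scales are used in nonconvex optimization [12]. Dyadic decompositions of running sums are standard in continual counting [13].

*Oracle complexity of fixed-point problems.* Zhou [14] proves the bound $\Theta(n+\sqrt nLR/\epsilon)$ for mean-square Lipschitz monotone inclusions in a Euclidean linear-span model. In the sup norm, oracles with bounded variance have complexity $\widetilde\Theta(\epsilon^{-3})$ [15, 16]. That model does not offer exact finite-sum access. Lower bounds for value iteration under a span restriction appear in [17]. Our first lower bound masks a chain behind a convex function, in the spirit of the wall function of [18].

### 1.6. Notation

The vector of ones is $\mathbf 1$, and $\odot$ is the coordinatewise product. Scalar functions, maxima, minima and variances act coordinatewise on vectors. The symbols $\widetilde O$ and $\widetilde\Theta$ hide logarithmic factors in the problem parameters.

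We write $\xi$ for a random index with $\mathbb E[F_\xi x]=Fx$. In (FP) it is uniform on $\{1,\dots,n\}$. Sections 2 and 3 hold for any finitely supported distribution of $\xi$, because they count *exact* evaluations of $F$ and *sampled* evaluations of $F_\xi$ separately. In (FP), an exact evaluation costs $n$ oracle calls.

### 1.7. Paper organization

Section 2 constructs the estimator, and Section 3 analyzes the method. Section 4 gives the lower bounds and treats operators without convexity. Section 5 turns to MDPs. The appendices contain the technical proofs.

## 2. Multiscale Variance-Reduced Estimators for $Fx^k$

### 2.1. A class of upper estimators

For $1\le k<K$, let $m_k$ be the largest power of two dividing $k$, and put $k^-:=k-m_k$. Thus $k^-$ is obtained by clearing the lowest nonzero binary digit of $k$. The iterate $x^{k^-}$ will be the snapshot for $x^k$. Define

$$e^k:=\widetilde F^k-Fx^k,\qquad v^{a,k}:=\operatorname{Var}_\xi\big(F_\xi x^a-F_\xi x^k\big)\in\mathbb R^p_+\quad(a\le k).$$

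In this variance the iterates are held fixed.

**Definition 1.** The vectors $\widetilde F^0,\dots,\widetilde F^{K-1}$ form an *upper multiscale estimator* if $e^0=0$ and

$$0\le e^k-e^{k^-}\le2\kappa\Big(h\mathbf 1+\frac{v^{k^-,k}}{m_kh}\Big),\qquad1\le k<K. \tag{4}$$

**Discussion.** The estimator is deliberately biased upward, which keeps every iterate above $x^\star$. Definition 1 does not require its error to be $O(h)$ in every coordinate, and with our batch sizes it need not be. We will show instead that the variances in (4) are small on average along the paths through which errors propagate.

### 2.2. The dyadic estimator

Fix $\Lambda\ge1$ and $b:=\lceil\Lambda/\kappa^2\rceil$. Set $\widetilde F^0:=Fx^0$. At iteration $k\ge1$, draw $bm_k$ fresh independent pairs $(\xi,\xi')$ of independent indices. For each pair, compute

$$Z:=F_\xi x^{k^-}-F_\xi x^k,\qquad Z':=F_{\xi'}x^{k^-}-F_{\xi'}x^k,\qquad Y:=\frac{Z+Z'}2-\frac{\kappa\,(Z-Z')^2}{2m_kh}.$$

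Let $\overline Y^k$ be the average of these vectors $Y$, and set

$$\widetilde F^k:=\widetilde F^{k^-}-\overline Y^k+\kappa h\mathbf 1. \tag{5}$$

The next lemma is proved in Appendix A.

**Lemma 1.** *Under Assumption 1(a,b), the estimator (5) satisfies Definition 1 with probability at least $1-2pKe^{-\Lambda}$. An epoch uses one exact evaluation and $2bJK$ sampled evaluations, and it stores $O(J)$ vectors.*

## 3. Convergence and Complexity Analysis of (VCKM)

### 3.1. Lyapunov function and descent lemma

For $W>0$, consider the Lyapunov function

$$\psi_W(w):=2Ww-w^2,\qquad0\le w\le W.$$

On $[0,W]$ it is concave, nondecreasing and $2W$-Lipschitz, with $\psi_W(0)=0$ and $\psi_W\le W^2$. We apply it to the distance that the iterates have moved since an earlier time $a$. The following lemma is proved in Appendix B.

**Lemma 2.** *Suppose that Assumption 1 holds, $F$ is a $(1-\alpha)$-contraction, $Fx^0\le x^0$, and $e^k\ge0$ for all $k<K$. Then $x^\star\le x^k$ and $Fx^k\le x^k$ for all $k\le K$.*

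*Moreover, for each $k<K$ there are a nonnegative matrix $Q_k$ and a vector $\chi^k\in\{0,1\}^p$ such that*

$$Q_k\mathbf 1\le\mathbf 1-\alpha\chi^k, \tag{6}$$

$$x^{k+1}-x^\star\le Q_k(x^k-x^\star)+\chi^k\odot e^k-h(\mathbf 1-\chi^k), \tag{7}$$

*and, for every $a\le k$ and every $W\ge(k+1-a)h$,*

$$Q_k\,\psi_W(x^a-x^k)+\chi^k\odot v^{a,k}\le\psi_W(x^a-x^{k+1})+2W\,\chi^k\odot e^k. \tag{8}$$

The same matrix $Q_k$ propagates the error in (7) and controls the variance in (8), for every earlier time $a$. This is what convexity provides. The matrices appear only in the analysis.

### 3.2. Linear convergence of (VCKM)

**Theorem 1.** *Suppose that Assumption 1 holds and $F$ is a $(1-\alpha)$-contraction. Run (VCKM) from a point satisfying (1), with the parameters (2) and an estimator satisfying Definition 1. Then*

$$Fx^K\le x^K,\qquad0\le x^K-x^\star\le\tfrac12\Delta\mathbf 1.$$

**Discussion.** Over a window of $m$ iterations, each coordinate moves by at most $mh$. The worst-case variance of a difference of iterates across that window is therefore of order $m^2h^2$.

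Inequality (8) shows that $m^2h^2$ bounds the *sum* of these variances over the window, up to a term that can be absorbed. The average variance is thus of order $mh^2$, and about $m$ samples reduce the error to order $h$. Since a window of length $m$ is opened only once every $m$ iterations, each scale costs a polylogarithmic number of samples per iteration.

**Proof of Theorem 1.** By (4), $e^k\ge0$ for all $k$, so Lemma 2 applies. It remains to bound $x^K_j-x^\star_j$ from above for a fixed coordinate $j$.

Let $\pi^K$ be the $j$th unit vector. For $k=K-1,\dots,0$, define

$$\pi^k:=Q_k^\top\pi^{k+1},\qquad\mu^k:=\pi^{k+1}\odot\chi^k,\qquad E_k:=\langle\mu^k,e^k\rangle.$$

Put $E:=\sum_{k=0}^{K-1}E_k$. All these quantities are nonnegative. By (6),

$$\langle\pi^k,\mathbf 1\rangle\le\langle\pi^{k+1},\mathbf 1\rangle-\alpha\langle\mu^k,\mathbf 1\rangle.$$

Consequently,

$$\langle\pi^0,\mathbf 1\rangle\le\langle\pi^k,\mathbf 1\rangle\le1,\qquad\sum_{k=0}^{K-1}\langle\mu^k,\mathbf 1\rangle\le\frac1\alpha. \tag{9}$$

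**Step 1.** *Reduction to the accumulated error.* Take the inner product of (7) with $\pi^{k+1}$ and sum over $k$. Using (1), (9), $Kh=\Delta$ and $\alpha K\ge4$, we obtain

$$\begin{aligned}
x^K_j-x^\star_j&\le\langle\pi^0,x^0-x^\star\rangle+E-h\sum_{k=0}^{K-1}\langle\pi^{k+1},\mathbf 1\rangle+h\sum_{k=0}^{K-1}\langle\mu^k,\mathbf 1\rangle\\
&\le(\Delta-Kh)\langle\pi^0,\mathbf 1\rangle+E+\frac h\alpha\ \le\ E+\frac\Delta4.
\end{aligned} \tag{10}$$

**Step 2.** *Total variance on a window.* For $1\le s<K$, define

$$I_s:=\{s,\dots,s+m_s-1\}\subseteq\{0,\dots,K-1\},\qquad E(I_s):=\sum_{k\in I_s}E_k.$$

Let $a\in\{s^-,s\}$ and $W:=2m_sh$. Then $W\ge(k+1-a)h$ for every $k\in I_s$. Taking the inner product of (8) with $\pi^{k+1}$ gives

$$\langle\mu^k,v^{a,k}\rangle\le\langle\pi^{k+1},\psi_W(x^a-x^{k+1})\rangle-\langle\pi^k,\psi_W(x^a-x^k)\rangle+2WE_k.$$

The sum over $k\in I_s$ telescopes. Since $0\le\psi_W\le W^2$, (9) yields

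$$\sum_{k\in I_s}\langle\mu^k,v^{a,k}\rangle\le W^2+2WE(I_s).$$

For $k\in I_s$, write

$$F_\xi x^{s^-}-F_\xi x^s=(F_\xi x^{s^-}-F_\xi x^k)-(F_\xi x^s-F_\xi x^k).$$

This shows that $v^{s^-,s}\le2v^{s^-,k}+2v^{s,k}$. Therefore

$$\sum_{k\in I_s}\langle\mu^k,v^{s^-,s}\rangle\le16m_s^2h^2+16m_sh\,E(I_s). \tag{11}$$

**Step 3.** *Summing over all scales.* The nonzero terms of the sequence $k,k^-,(k^-)^-,\dots$ are exactly the indices $s$ with $k\in I_s$. There are at most $J$ of them. Unrolling (4) gives

$$e^k\le2\kappa\sum_{s:\,k\in I_s}\Big(h\mathbf 1+\frac{v^{s^-,s}}{m_sh}\Big).$$

Take the inner product with $\mu^k$, sum over $k$, and apply (11):

$$E\le2\kappa\sum_{s=1}^{K-1}\big(17m_sh+16E(I_s)\big).$$

For each $0\le l<J$, exactly $K/2^{l+1}$ indices $s$ have $m_s=2^l$. Hence $\sum_sm_s=JK/2$. Also $\sum_sE(I_s)\le JE$. It follows that

$$E\le17\kappa J\Delta+32\kappa JE=0.17\,\Delta+0.32\,E.$$

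Thus $E\le\Delta/4$, and (10) completes the proof. $\square$

### 3.3. Oracle complexity

**Theorem 2.** *Suppose that Assumption 1 holds. Let $\bar x\in\mathbb R^p$, $\epsilon>0$ and $\delta\in(0,1)$ be given.*

*(a) Let $F$ be a $(1-\alpha)$-contraction, and put*

$$\Delta_0:=\frac{2\|F\bar x-\bar x\|}{\alpha},\qquad N:=\big\lceil\log_2\max\{2,\Delta_0/\epsilon\}\big\rceil.$$

*With probability at least $1-\delta$, restarted (VCKM) returns $x$ with $\|x-x^\star\|\le\epsilon$. It uses $N+1$ exact evaluations, and the number of sampled evaluations is*

$$O\Big(\frac N\alpha\log^3\frac4\alpha\,\log\frac{4pN}{\alpha\delta}\Big).$$

*(b) Let $F$ have a fixed point $x^\star$ with $\|\bar x-x^\star\|\le R$, where $\epsilon\le R$. With probability at least $1-\delta$, we can find $x$ with $\|x-Fx\|\le\epsilon$. The number of oracle calls for (FP) is*

$$O\Big(n\log\frac{4R}\epsilon+\frac R\epsilon\log^4\frac{4R}\epsilon\,\log\frac{4pR}{\epsilon\delta}\Big).$$

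**Proof.** (a) If $\Delta_0=0$, return $\bar x$. Otherwise start from $x^0:=\bar x+(\Delta_0/2)\mathbf 1$. The contraction property gives $\|\bar x-x^\star\|\le\Delta_0/2$, and also

$$Fx^0\le F\bar x+(1-\alpha)\tfrac{\Delta_0}2\mathbf 1\le\bar x+\alpha\tfrac{\Delta_0}2\mathbf 1+(1-\alpha)\tfrac{\Delta_0}2\mathbf 1=x^0.$$

So (1) holds with $\Delta=\Delta_0$.

Run $N$ epochs with $\Lambda:=\log(2pKN/\delta)$. By Lemma 1, all of them satisfy Definition 1 with probability at least $1-\delta$. By Theorem 1, each epoch then restores (1) with $\Delta$ halved, and the iterates stay above $x^\star$. The evaluation counts follow from Lemma 1, since $K<8/\alpha$ and $b=O(J^2\Lambda)$.

(b) Put $\alpha:=\epsilon/(4R)$ and $F_i^\alpha x:=(1-\alpha)F_ix+\alpha\bar x$. These operators satisfy Assumption 1, and their average $F^\alpha$ is a $(1-\alpha)$-contraction. Its fixed point $x^\alpha$ satisfies

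$$\|x^\alpha-x^\star\|\le(1-\alpha)\|x^\alpha-x^\star\|+\alpha R,$$

so $\|x^\alpha-x^\star\|\le R$. Hence

$$\|Fx^\alpha-x^\alpha\|=\alpha\|Fx^\alpha-\bar x\|\le2\alpha R=\epsilon/2.$$

The residual $x\mapsto\|x-Fx\|$ is $2$-Lipschitz. It therefore suffices to apply (a) to $F^\alpha$ with accuracy $\epsilon/4$. Since $\|F^\alpha\bar x-\bar x\|\le2R$, this takes $N=O(\log(4R/\epsilon))$ epochs. $\square$

## 4. Lower Bounds and the Role of Convexity

An algorithm in this section may choose its indices, its query points and its output by any randomized rule. It receives $n$, $p$, $\bar x$, $R$ and $\epsilon$. It must return $x$ with $\|x-Fx\|\le\epsilon$, with probability at least $2/3$, on every instance of the given class that has a fixed point within distance $R$ of $\bar x$. Its complexity is its worst-case number of oracle calls.

**Theorem 3.** *There is an absolute constant $c>0$ with the following property. Let $n\ge1$ and $\tau:=R/\epsilon\ge16$. In some dimension $p=O(\tau^4+\tau\log n)$:*

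*(a) every algorithm for the class defined by Assumption 1 needs at least $c(n+\tau)$ calls;*

*(b) every algorithm for the class defined by Assumption 1(a,b) needs at least*

$$c\Big(n+\tau\sqrt{n/\log(n\tau)}\Big)$$

*calls.*

The proof is in Appendix C. Part (a) matches Theorem 2(b) up to logarithmic factors. Part (b) is matched by the next result. It combines the truncated recursive estimator of [6] with periodic exact evaluations, and we include it to complete the comparison.

**Proposition 1.** *Suppose that only Assumption 1(a) holds and $\epsilon\le R$. With probability at least $1-\delta$, residual $\epsilon$ can be reached with*

$$O\Big(\Big(n+\frac{\sqrt nR}\epsilon\log\frac{4pR}{\epsilon\delta}\Big)\log\frac{4R}\epsilon\Big)$$

*oracle calls.*

**Proof.** The anchoring argument in Theorem 2(b) uses only nonexpansiveness. It therefore suffices to halve a bound $\|x^0-x^\star\|\le\Delta$ for a $(1-\alpha)$-contraction with nonexpansive summands.

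Put $h:=\alpha\Delta/4$, $K:=\lceil2/\alpha\rceil$, $q:=\lceil\sqrt n\rceil$ and $b:=\lceil2q\Lambda\rceil$. If $q$ divides $k$, let $\widetilde F^k:=Fx^k$. Otherwise, obtain $\widetilde F^k$ by adding to $\widetilde F^{k-1}$ the average of $b$ fresh samples of $F_\xi x^k-F_\xi x^{k-1}$. Let $x^{k+1}$ be the coordinatewise projection of $\widetilde F^k$ onto $[x^k-h\mathbf 1,x^k+h\mathbf 1]$.

Each coordinate of $\widetilde F^k-Fx^k$ is a sum of at most $qb$ martingale differences, each with conditional range at most $2h/b$. By the Azuma–Hoeffding inequality, $\|\widetilde F^k-Fx^k\|\le h$ for all $k<K$ with probability at least $1-2pKe^{-\Lambda}$.

On this event, suppose that $\|x^k-x^\star\|\le\rho$ for some $\rho\ge\Delta/2$. Then

$$\|\widetilde F^k-x^\star\|\le(1-\alpha)\rho+h\le\rho-h.$$

The projection satisfies

$$\min\{\widetilde F^k,x^k+h\mathbf 1\}\le x^{k+1}\le\max\{\widetilde F^k,x^k-h\mathbf 1\},$$

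so $\|x^{k+1}-x^\star\|\le\rho-h$. By induction, $\|x^k-x^\star\|\le\max\{\Delta-kh,\Delta/2\}$, which equals $\Delta/2$ at $k=K$.

An epoch costs at most $n(1+K/q)+2bK=O(n+\sqrt n\Lambda/\alpha)$ calls. Taking $N=O(\log(4R/\epsilon))$ epochs and $\Lambda=\log(2pKN/\delta)$ proves the claim. $\square$

**Discussion.** In the sup norm, convexity together with order preservation plays the role that cocoercivity plays in the Euclidean norm: it removes the factor $\sqrt n$. Theorem 3 concerns black-box access. It does not exclude faster algorithms that inspect an explicitly given MDP or game.

## 5. Application to Markov Decision Processes

We count arithmetic operations, comparisons and draws of uniform random numbers at unit cost. A policy is *$\epsilon$-optimal* if its value is within $\epsilon$ of the optimum at every state.

### 5.1. Discounted and average-reward problems

**Theorem 4.** *Consider an MDP with $p$ state–action pairs, rewards in $[0,1]$ and a transition matrix $P$ given in sparse form. Let $\epsilon,\delta\in(0,1)$.*

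*(a) For the discount factor $\gamma$, put $\ell:=\log\frac4{(1-\gamma)\epsilon}$. With probability at least $1-\delta$, we can compute an $\epsilon$-optimal policy, and the optimal $Q$-function to accuracy $\epsilon$, in time*

$$O\Big(\mathrm{nnz}(P)\,\ell+\frac p{1-\gamma}\,\ell^4\log\frac{4p}{(1-\gamma)\epsilon\delta}\Big).$$

*(b) Suppose that the average-reward optimality equation*

$$g^\star+u(s)=\max_a\{r(s,a)+(Pu)(s,a)\}$$

*has a solution with $g^\star\in\mathbb R$ and $\max u-\min u\le B$, where $B$ is known. With probability at least $1-\delta$, we can compute a policy whose gain is at least $g^\star-\epsilon$ from every state, in time*

$$\widetilde O\big(\mathrm{nnz}(P)+p(B+1)/\epsilon\big).$$

**Proof.** (a) Let $\xi$ consist of one independent draw $\xi(s,a)\sim P(\cdot\mid s,a)$ for each pair, and set

$$(F_\xi x)(s,a):=r(s,a)+\gamma\max_{a'}x\big(\xi(s,a),a'\big).$$

These operators satisfy Assumption 1. Their mean is the $\gamma$-contraction (3).

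Alias tables for all rows of $P$ take $O(\mathrm{nnz}(P))$ time to build and give each draw in $O(1)$ time [19]. Computing the maximum at every state takes $O(p)$ time. Thus a sampled evaluation costs $O(p)$, and an exact one costs $O(\mathrm{nnz}(P))$.

Apply Theorem 2(a) with $\bar x=0$, $\alpha=1-\gamma$ and accuracy $(1-\gamma)\epsilon/2$. This takes $N=O(\ell)$ epochs. A policy that is greedy for $x$ loses at most $2\|x-x^\star\|/(1-\gamma)$ in value [20], so it is $\epsilon$-optimal.

(b) We use the standard reduction to discounting; see, e.g., [21]. Choose $1-\gamma=\epsilon/(B+1)$, and shift $u$ so that $-B\le u\le0$. The vector $V:=g^\star\mathbf 1/(1-\gamma)+u$ satisfies $V\le\max_a\{r+\gamma PV\}$, because $\gamma Pu\ge Pu$. Hence the optimal discounted value is at least $g^\star/(1-\gamma)-B$ at every state.

Use (a) to find a policy $\pi$ whose discounted value $V^\pi$ is within $1$ of the optimum. Let $P_\pi^\infty$ be the Cesàro limit of the powers of its transition matrix. The gain of $\pi$ is

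$$P_\pi^\infty r_\pi=(1-\gamma)P_\pi^\infty V^\pi\ge\big(g^\star-(1-\gamma)(B+1)\big)\mathbf 1=(g^\star-\epsilon)\mathbf 1.\qquad\square$$

### 5.2. The generative model

Suppose now that $P$ is unknown, but a next state can be sampled for any pair in constant time. Assume that all states have the same action set.

We use the following result of Li, Wei, Chi and Chen [22, Theorem 1 and its tie-breaking lemma]. For $0<\epsilon\le1/(1-\gamma)$, draw

$$n=\Theta\Big(\frac1{(1-\gamma)^3\epsilon^2}\log\frac{p}{(1-\gamma)\epsilon\delta}\Big)$$

transitions per pair, with a sufficiently large constant. Add to the rewards independent uniform perturbations of the inverse-polynomial size specified there. With probability $1-O(\delta)$, the optimal policy of this empirical MDP is $\epsilon$-optimal for the true MDP. Moreover, at each state its action exceeds all others in empirical optimal $Q$-value by an inverse polynomial in $p$, $1/(1-\gamma)$, $1/\epsilon$ and $1/\delta$.

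**Corollary 1.** *For every $0<\epsilon\le1/(1-\gamma)$, an $\epsilon$-optimal policy can be computed with probability $1-O(\delta)$ using*

$$\widetilde O\big(p(1-\gamma)^{-3}\epsilon^{-2}\big)$$

*samples and time.*

**Proof.** The empirical Bellman operator is an instance of (FP), in which $F_i$ uses the $i$th sample of every pair. Apply Theorem 2(a) with an accuracy below half the action gap. The greedy policy is then the empirical optimal policy. The time is $\widetilde O(pn+p/(1-\gamma))$, and $(1-\gamma)^{-3}\epsilon^{-2}\ge1/(1-\gamma)$ throughout the stated range. $\square$

The sample bound is that of [22]; the running time is the new part. The algorithm of [6] attains this time for $\epsilon=O((1-\gamma)^{-1/2})$.

## Appendix A. Proof of Lemma 1

By construction, $0\le x^a-x^k\le(k-a)h\mathbf 1$ for $a\le k$, whatever the estimates are. Assumption 1(a,b) then gives

$$0\le F_\xi x^a-F_\xi x^k\le(k-a)h\mathbf 1. \tag{12}$$

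Fix $k\ge1$, condition on the history before its batch is drawn, and fix a coordinate. Put $W:=m_kh$. The scalars $Z$ and $Z'$ are independent and identically distributed in $[0,W]$. Let $z$ be their mean and $v$ their variance.

We have $\mathbb EY=z-\kappa v/W$. Since $-\kappa W/2\le Y\le W$, we also have $|Y-\mathbb EY|\le3W/2$. Finally, $\mathbb E(Z-Z')^4\le2W^2v$, so

$$\sqrt{\operatorname{Var}Y}\le\sqrt{v/2}+\frac\kappa{2W}\sqrt{2W^2v}=(1+\kappa)\sqrt{v/2}\le\sqrt v.$$

Apply Bernstein's inequality [23] to the $M:=bm_k$ samples. With probability at least $1-2e^{-\Lambda}$,

$$|\overline Y^k-\mathbb EY|\le\sqrt{\frac{2v\Lambda}M}+\frac{W\Lambda}M\le\frac{\kappa v}W+\Big(\frac1{2\kappa}+1\Big)\frac{W\Lambda}M\le\frac{\kappa v}W+\kappa h.$$

The second inequality is Young's inequality. The third uses $\kappa\le1/2$ and $b\ge\Lambda/\kappa^2$. It follows that

$$0\le z-\overline Y^k+\kappa h\le2\kappa(h+v/W).$$

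By (5), the middle expression is the chosen coordinate of $e^k-e^{k^-}$. A union bound over coordinates and iterations proves (4).

Each pair of indices costs four sampled evaluations, so the total is $4b\sum_{k=1}^{K-1}m_k=2bJK$. At time $k$, only the iterates and estimates with indices $k,k^-,(k^-)^-,\dots,0$ need to be kept. Batch averages can be accumulated one sample at a time. $\square$

## Appendix B. Proof of Lemma 2

**The order invariants.** Suppose that $Fx^k\le x^k$. Since $\widetilde F^k\ge Fx^k$ and $x^{k+1}\le x^k$,

$$Fx^{k+1}\le Fx^k\le\min\{x^k,\widetilde F^k\}\le x^{k+1}.$$

Thus $Fx^k\le x^k$ for all $k$. Applying $F$ repeatedly to this inequality and passing to the limit gives $x^\star\le x^k$.

**The matrices.** Fix $k$ and a coordinate $j$. For each $\xi$, choose a subgradient $q_\xi$ of $x\mapsto(F_\xi x)_j$ at $x^k$. This function is nondecreasing and $1$-Lipschitz, so $q_\xi\ge0$ and $\langle q_\xi,\mathbf 1\rangle\le1$.

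The mean $q:=\mathbb Eq_\xi$ is a subgradient of $x\mapsto(Fx)_j$ at $x^k$. This function is $(1-\alpha)$-Lipschitz, so $\langle q,\mathbf 1\rangle\le1-\alpha$.

We define row $j$ of $Q_k$ in two cases. In both, the arguments of $\psi_W$ in (8) lie in $[0,W]$, because $W\ge(k+1-a)h$.

*Case 1: $\widetilde F^k_j<x^k_j-h$.* Set $\chi^k_j:=0$, and let row $j$ of $Q_k$ be the $j$th unit vector. Here $x^{k+1}_j=x^k_j-h$, so coordinate $j$ of (6) and (7) holds with equality. Coordinate $j$ of (8) holds because $\psi_W$ is nondecreasing.

*Case 2: $\widetilde F^k_j\ge x^k_j-h$.* Set $\chi^k_j:=1$, and let row $j$ of $Q_k$ be $q$. Then coordinate $j$ of (6) holds, and

$$x^{k+1}_j\le\widetilde F^k_j=(Fx^k)_j+e^k_j. \tag{13}$$

The subgradient inequality gives $(Fx^k)_j-x^\star_j\le\langle q,x^k-x^\star\rangle$. With (13), this proves coordinate $j$ of (7).

For (8), put $w:=x^a-x^k$ and $D_\xi:=(F_\xi x^a-F_\xi x^k)_j$. The subgradient inequality and (12) give

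$$0\le\langle q_\xi,w\rangle\le D_\xi\le W.$$

Apply Jensen's inequality to the weights $q_\xi$, placing the missing mass at $0$. Since $\psi_W(0)=0$ and $\psi_W$ is nondecreasing,

$$\langle q_\xi,\psi_W(w)\rangle\le\psi_W(\langle q_\xi,w\rangle)\le\psi_W(D_\xi).$$

Because $\psi_W$ is quadratic, taking expectations yields

$$\langle q,\psi_W(w)\rangle\le\psi_W(\mathbb ED_\xi)-v^{a,k}_j. \tag{14}$$

Next, $Fx^a\le x^a$ and (13) imply

$$\mathbb ED_\xi=(Fx^a)_j-(Fx^k)_j\le x^a_j-x^{k+1}_j+e^k_j.$$

Both $\mathbb ED_\xi$ and $x^a_j-x^{k+1}_j$ lie in $[0,W]$. As $\psi_W$ is nondecreasing and $2W$-Lipschitz there,

$$\psi_W(\mathbb ED_\xi)\le\psi_W(x^a_j-x^{k+1}_j)+2We^k_j.$$

Combining this with (14) proves coordinate $j$ of (8). $\square$

## Appendix C. Proof of Theorem 3

By translation and scaling, take $\bar x=0$, $R=1$ and $\epsilon=1/\tau$. We use random instances, so it suffices to bound the success probability of a deterministic algorithm. Instances can be padded with coordinates on which every $F_i$ vanishes. We may therefore prove the terms of each bound separately.

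### C.1. The term $n$

Let $p=1$. Choose an index $o$ and a sign $\sigma$ uniformly and independently. Set $F_o\equiv n\sigma$ and $F_i\equiv0$ for $i\ne o$. Then $F\equiv\sigma$, and a successful output has sign $\sigma$.

With at most $n/4$ calls, the algorithm queries $o$ with probability at most $1/4$. Otherwise it learns nothing about $\sigma$. Its success probability is thus at most $5/8$.

### C.2. The term $\tau$

All summands will be equal to $F$. Put

$$L:=\lfloor\tau/8\rfloor,\qquad r:=8L,\qquad d:=10L^2r.$$

Write $x=(x_1,\dots,x_L)$ with blocks $x_l\in\mathbb R^d$. Choose $a_1,\dots,a_L$ independently and uniformly from $\{1,\dots,d\}$. Let $w(z)$ be the average of the $r$ largest entries of $z$. Define

$$(Fx)_{1,a}:=\mathbb 1\{a=a_1\},\qquad(Fx)_{l+1,a}:=\begin{cases}\max\{w(x_l),x_{l,a_l}\},&a=a_{l+1},\\ w(x_l),&a\ne a_{l+1}.\end{cases}$$

This operator satisfies Assumption 1. It maps $[0,1]^{Ld}$ into itself, so it has a fixed point there.

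**A solution reveals $a_L$.** Suppose that $\|x-Fx\|\le\epsilon$. By induction on $l$, we have $x_{l,a_l}\ge1-l\epsilon$, and every entry of $x_l$ is at most $1+l\epsilon\le2$.

Let $B_l$ be the maximum of $0$ and the entries of $x_l$ outside position $a_l$. Then $B_1\le\epsilon$ and

$$B_{l+1}\le B_l+2/r+\epsilon.$$

Hence $B_L\le3/8$, whereas $x_{L,a_L}\ge7/8$. So $a_L$ is the position of the unique largest entry of $x_L$.

**Each call reveals at most one position.** Consider an algorithm with $L-1$ calls. Answer its $t$th query $x$ with a simulated oracle that returns the true blocks $1,\dots,t$ of $Fx$, and returns $w(x_l)\mathbf 1$ in block $l+1$ for $l\ge t$. This answer depends only on $x$ and $a_1,\dots,a_t$. It is correct unless $x_{l,a_l}>w(x_l)$ for some $l\ge t$.

In the simulation, the $t$th query is independent of $a_t,\dots,a_L$. Fewer than $r$ entries of a block exceed $w$. Some answer is therefore incorrect with probability at most $L^2r/d=1/10$.

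The simulated output is independent of $a_L$, so the real algorithm succeeds with probability at most $1/10+1/d<2/3$. At least $L\ge\tau/16$ calls are needed. Together with C.1, this proves part (a).

### C.3. The term $\tau\sqrt{n/\log(n\tau)}$

Put

$$\beta:=\sqrt{32\log(n\tau)/n}.$$

If $\beta>1/3$, the term to be proved is $O(\tau)$. If $\beta\tau<8$, it is $O(n)$. Part (a) covers both cases, so assume that $\beta\le1/3$ and $\beta\tau\ge8$. Set

$$L:=\lfloor\beta\tau/8\rfloor,\qquad\eta:=4\epsilon/\beta,\qquad m:=\lceil14\log(n\tau)\rceil,\qquad q:=\lfloor1/(6\beta^2)\rfloor.$$

Then $L\eta\le1/2$ and $Lq\ge\tau/(192\beta)$. We show that $T:=Lq$ calls do not suffice.

**The instance.** There are $L$ blocks. Block $l$ has $2m$ coordinates $x_{l,a,\sigma}$, where $1\le a\le m$ and $\sigma\in\{-1,1\}$.

Choose independent uniform signs $s_{l,a}$, and let $S_l:=\{(a,s_{l,a}):1\le a\le m\}$. Given these signs, choose independent $\zeta_{i,l,a}\in\{-1,1\}$ with mean $\beta s_{l,a}$. We call the vector $(\zeta_{i,l,a})_{a}$ *row $i$ of block $l$*.

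Let $M(x_l)$ be the midpoint of the $m$th and $(m+1)$st largest entries of $x_l$. Define $u_1^\pm:=\pm1$ and

$$u^+_{l+1}(x):=\max\Big\{M(x_l),\min_{S_l}x_l\Big\},\qquad u^-_{l+1}(x):=\min\Big\{M(x_l),\max_{S_l^c}x_l\Big\}.$$

The summands are

$$(F_ix)_{l,a,\sigma}:=\min\Big\{u_l^+(x),\ \max\big\{u_l^-(x),\ x_{l,a,\sigma}+\eta\sigma\zeta_{i,l,a}\big\}\Big\}.$$

They are order-preserving and nonexpansive, and they map $[-1,1]^{2mL}$ into itself. Hence $F$ has a fixed point in this cube.

Say that $x$ *identifies block $l$* if

$$\min_{S_l}x_l>\max_{S_l^c}x_l.$$

A given $x$ can identify block $l$ for at most one value of $S_l$. If $x$ does not identify block $l$, then $u^+_{l+1}(x)=u^-_{l+1}(x)=M(x_l)$. In that case block $l+1$ of every $F_ix$ equals $M(x_l)\mathbf 1$.

**A solution identifies the last block.** By Hoeffding's inequality and a union bound, the event

$$\frac1n\sum_{i=1}^ns_{l,a}\zeta_{i,l,a}\ge\frac\beta2\qquad\text{for all }l,a \tag{15}$$

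fails with probability at most

$$Lm\,e^{-n\beta^2/8}\le15(n\tau)^{-2}.$$

Assume (15) and $\|x-Fx\|\le\epsilon$. Put $A_l:=1-(l-1)\eta$. Suppose that $u_l^+(x)\ge A_l$ and $u_l^-(x)\le-A_l$, as is true for $l=1$.

If a coordinate in $S_l$ had value $z<A_l-\eta$, the upper clipping would be inactive for every summand. By (15), the corresponding coordinate of $Fx$ would be at least $z+\eta\beta/2=z+2\epsilon$, a contradiction. Symmetrically, no coordinate in $S_l^c$ exceeds $-A_l+\eta$. Thus

$$\min_{S_l}x_l\ge A_{l+1},\qquad\max_{S_l^c}x_l\le-A_{l+1},$$

which continues the induction. Since $A_{L+1}\ge1/2$, the point $x$ identifies block $L$.

**Identifying a block takes many calls.** Split the $T$ calls into $L$ consecutive stages of $q$ calls each. Regard the output as an additional point of stage $L$.

In stage $l$, let a simulated oracle answer $(i,x)$ with the true blocks $1,\dots,l$ of $F_ix$, and with $M(x_{l'})\mathbf 1$ in block $l'+1$ for $l'\ge l$. This answer is correct unless $x$ identifies some block $l'\ge l$. It depends on the instance only through the data of blocks $1,\dots,l-1$ and row $i$ of block $l$.

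A point chosen in stage $l$ of the simulation is therefore independent of $S_{l'}$ for $l'>l$. It identifies such a block with probability at most $2^{-m}$.

For block $l$ itself, the point depends on at most $q$ rows. Given $S_l$, the rows are independent and identically distributed. We may thus generate the distinct rows that are read from a list of $q$ rows drawn in advance, and give the algorithm the whole list.

For one sign $s_{l,a}$, the Kullback–Leibler divergence between the two possible laws of its $q$ observations is

$$q\beta\log\frac{1+\beta}{1-\beta}\le3q\beta^2\le\frac12.$$

By Pinsker's inequality, their total variation distance is at most $1/2$. The best probability of guessing this sign is therefore at most $3/4$. The $m$ signs and their observations are independent across $a$. Hence the point identifies block $l$ with probability at most $(3/4)^m\le(n\tau)^{-4}$.

There are at most $(T+1)L\le2(n\tau)^2$ pairs consisting of a point and a block. So, except with probability $2(n\tau)^{-2}$, the simulation agrees with the real execution and the output does not identify block $L$.

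Together with (15), this bounds the success probability by $17(n\tau)^{-2}<2/3$. Since

$$T\ge\frac{\tau}{192\beta}=\Omega\Big(\tau\sqrt{n/\log(n\tau)}\Big),$$

part (b) follows. $\square$
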